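\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tor}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bpi}{\boldsymbol\pi}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Fluctuations in the Boltzmann limit]{Sharp order and Gaussian law of the fluctuations in the Boltzmann limit of a random Schr\"odinger evolution}
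\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on $\Z^3$ with Gaussian disorder of small strength $\lambda$, on the kinetic scale. For two classes of WKB initial data we determine the order in $r$-th mean of the fluctuations of the Wigner transform, and prove a central limit theorem, at all macroscopic times. For a strictly convex phase with momenta in the lower part of the band, the order is $\lambda^{3+o(1)}$. For a linear phase it is $\lambda^2$, and we compute the limiting covariance. We also give a moment bound and a Gaussian approximation for arbitrary $\ell^2$ data.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=H_0+\lambda V$ be the Anderson Hamiltonian on $\ell^2(\Z^3)$, with independent standard Gaussian site potentials. On scales $\lambda^{-2}$ of space and time, the averaged Wigner transform of $e^{-itH}\phi_0$ converges to a solution $F_T$ of a linear Boltzmann equation \cite{C1}. The continuum version of this result is due to Spohn \cite{Sp} for short times, and to Erd\H os and Yau \cite{EY} for all times.

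Let $Z$ be the rescaled Wigner transform at macroscopic time $T$, integrated against a test function $J$. Chen \cite{C2} proved that
\begin{equation}\label{chen}
\|Z-\E Z\|_{L^r}\le C\lambda^{1/(300r)}
\end{equation}
for WKB data satisfying a ``concentration of singularity'' condition. His examples are linear phases and phases with nondegenerate Hessian. Butz \cite{Bu} removed the condition, with a bound $C\lambda^{c/r}$, and proposed a central limit theorem as the next problem. For potentials that decorrelate in time, a limit theorem for the fluctuations is proved in \cite{KR}, and the influence of the initial state is studied in \cite{BP}. For static potentials, later work has mainly addressed longer times; see \cite{ESY,BDH2} and the proposed proof of diffusion at fixed disorder in \cite{Gao}. These papers do not identify the size or the law of $Z-\E Z$.

We answer Butz's question for an open set of phases with nondegenerate Hessian, and for linear phases. In the first case, the exponent $1/(300r)$ in \eqref{chen} can be replaced by any number less than $3$, and by no number greater than $3$. In the second case, the exact exponent is $2$. In both cases the normalized fluctuations become Gaussian. The reason for the difference is that a linear phase occupies one energy window of width $\lambda^2$. A curved phase occupies $\lambda^{-2}$ such windows, and their contributions add incoherently.

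We use Gaussian calculus instead of graph expansions. From Black, Drogin and Hern\'andez \cite{BDH1,BDH2} we take the use of the noncommutative Khintchine inequality for $\ell^p\to\ell^q$ resolvent bounds, and the derivation of a local law from them. Our Gaussian approximation is a second order Poincar\'e inequality in the sense of Chatterjee \cite{Cha}, proved by a martingale embedding as in \cite{EMZ}. The Langevin description of mesoscopic fluctuations comes from the physics literature \cite{ZS,AAS}. To these ideas we add a contraction estimate showing that the $\ell^p$ norm of a wave is controlled by that of its mean, a Langevin identity with a controlled remainder, and a Schatten class estimate expressing the orthogonality of different energies.

Some questions remain open. We do not obtain the sharp order for every WKB phase, in particular not beyond caustics. For convex phases we determine the exponent, but not a limiting constant or a possible logarithmic factor. Finally, our limit theorems are centered at $\E Z$, for which we prove only $|\E Z-\la J,F_T\ra|\le C_\eps\lambda^{1-\eps}$.

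\section{The model and statement of main results}

Let $\Tor^3=(\R/2\pi\Z)^3$ with normalized measure $dk$, and $\widehat f(k)=\sum_xe^{-ikx}f(x)$. The operator $H_0$ is the Fourier multiplier
\[
e(k)=\sum_{j=1}^3(1-\cos k_j),\qquad v(k):=\nabla e(k).
\]
The potential is $V(x)=\omega_x$, with $\omega_x$ independent standard Gaussians. We put
\[
\eta=\lambda^2,\qquad t=T/\eta,\qquad U_s=e^{-isH},\qquad U^0_s=e^{-isH_0},\qquad \phi_s=U_s\phi_0 .
\]
For a real Schwartz function $J$ on $\R^3\times\Tor^3$, the rescaled Wigner transform tested against $J$ is
\[
Z=Z(J,T)=\la\phi_t,\Op(J)\phi_t\ra,\qquad
\Op(J)_{xy}=\int J\big(\eta\tfrac{x+y}2,k\big)e^{ik(x-y)}dk .
\]
Set $Z^\circ=Z-\E Z$. Let $\nu_E(dk)=2\pi\delta(e(k)-E)\,dk$. The linear Boltzmann evolution is given by $\la J,F_T\ra=\la e^{T\cB}J,F_0\ra$, where
\begin{equation}\label{B}
\cB a(X,k)=v(k)\cdot\nabla_Xa(X,k)+\int\big(a(X,k')-a(X,k)\big)\,\nu_{e(k)}(dk').
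\end{equation}
WKB data, with $\|h\|_{L^2}=1$, and their limiting Wigner measures are
\begin{equation}\label{wkb}
\phi_0(x)=\eta^{3/2}h(\eta x)e^{iS(\eta x)/\eta},\qquad F_0=|h(X)|^2\,\delta(k-\nabla S(X)).
\end{equation}
We write $d_r$ for the $r$-Wasserstein distance between laws on $\R$. In the following theorems, $T>0$, $r\ge2$ and $\eps>0$ are arbitrary and fixed, and $\lambda$ is small.

The first result concerns arbitrary data. Let $Q_E=|H_0-E-i\eta|^{-1/2}$, where we use the same letter for a multiplier and its symbol, and let
\[
n_E=\big\|(Q_E^2|\widehat\phi_0|)^\vee\big\|_{\ell^4},\qquad \cN=\lambda+\int_\R n_E^2\,dE .
\]

\begin{theorem}\label{thm1}
Uniformly over all $\phi_0$ with $\|\phi_0\|_2\le1$,
\[
\|Z^\circ\|_{L^r}\le C\lambda^{1-\eps}\cN,\qquad
d_r\big(Z^\circ,N(0,\Var Z)\big)\le C\lambda^{3/2-\eps}\cN .
\]
Here $\cN\le C\lambda^{-1/2-\eps}$ always, $\cN\le C\lambda^{-\eps}$ if $\widehat\phi_0$ is uniformly bounded, and $\cN\le C\lambda$ for \eqref{wkb} with $h$ of Schwartz class and $S$ linear.
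\end{theorem}

Our main result concerns curved phases. Let $\Psi(\alpha)$ be the value of $\la J,F_T\ra$ when the collision term in \eqref{B} is multiplied by $\alpha^2$.

\begin{theorem}\label{thm2}
In \eqref{wkb}, let $h\in C_c^\infty$. Assume that $S$ is smooth, that its Hessian is positive definite on the convex hull of $\supp h$, and that
\[
\nabla S(\supp h)\subset\{k\in(-\tfrac\pi2,\tfrac\pi2)^3:\ 0<e(k)<1\}.
\]
Then $|\E Z-\la J,F_T\ra|\le C\lambda^{1-\eps}$, and
\[
\|Z^\circ\|_{L^r}\le C\lambda^{3-\eps},\qquad
d_r\big(Z^\circ,N(0,\Var Z)\big)\le C\lambda^{7/2-\eps}.
\]
The test functions with $\Psi'(1)=0$ form a hyperplane. For every other $J$,
\[
\Var Z\ge c\lambda^6,\qquad
d_r\big(Z^\circ/\sqrt{\Var Z},\,N(0,1)\big)\le C\lambda^{1/2-\eps}.
\]
\end{theorem}

\subsection{Linear phases}

Let $S(X)=p\cdot X$ and let $h$ be of Schwartz class. Put
\[
E_0=e(p),\qquad \nu=\nu_{E_0},\qquad \sigma=\nu(\Tor^3),\qquad h_\tau(X)=e^{-\sigma\tau/2}h(X-\tau v(p)).
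\]
Define complex measures $F_{\tau,\tau'}(X,dk)$ by the Volterra equation
\begin{equation}\label{F}
\begin{split}
F_{\tau,\tau'}(X,dk)={}&h_\tau(X)\overline{h_{\tau'}(X)}\,\delta_p(dk)\\
&+\nu(dk)\int_0^{\tau\wedge\tau'}e^{-\sigma u}F_{\tau-u,\tau'-u}(X-uv(k),\Tor^3)\,du .
\end{split}
\end{equation}
For $\tau\le\tau'$, this is the Boltzmann evolution over time $\tau$ of $h\,\overline{h_{\tau'-\tau}}\,\delta_p$. In particular, $F_{\tau,\tau}=F_\tau$. Given $(J,T)$ and $(J',T')$, let $a_\tau=e^{(T-\tau)\cB}J$ and $a'_{\tau'}=e^{(T'-\tau')\cB}J'$, and set
\begin{equation}\label{cov}
\begin{split}
\cC(J,T;J',T')=\int_0^T\!\!d\tau\int_0^{T'}\!\!d\tau'\int dX\iint&\big(a_\tau(X,k)-a_\tau(X,k')\big)\big(a'_{\tau'}(X,k)-a'_{\tau'}(X,k')\big)\\
&\times F_{\tau,\tau'}(X,dk)\,\overline{F_{\tau,\tau'}(X,dk')} .
\end{split}
\end{equation}
We write $\bpi=(\pi,\pi,\pi)$. The next theorem excludes sixteen values of $p$.

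\begin{theorem}\label{thm3}
Assume that $2p\notin\{0,\bpi\}$ in $\Tor^3$. Then $|\E Z-\la J,F_T\ra|\le C\lambda^{1-\eps}$, and
\[
\Cov\big(Z(J,T),Z(J',T')\big)=\lambda^4\big(\cC(J,T;J',T')+O(\lambda^{1/2-\eps})\big).
\]
Any finite family of the variables $\lambda^{-2}Z^\circ(J,T)$ converges, in law and with all moments, to the centered Gaussian family with covariance $\cC$. The limiting variance is positive whenever
\begin{equation}\label{pos}
\big(J(X,k)-J(X,p)\big)\,h(X-Tv(p))\,h(X-Tv(k))\ne0
\end{equation}
for some $X$ and some $k\in\supp\nu$.
\end{theorem}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We first fix conventions for the whole paper. We then reduce the theorem to the lemmata of Section \ref{sec4}.

\subsection{Conventions}

An error is \emph{negligible} if it can be made smaller than any prescribed power of $\lambda$, by a suitable choice of the large constants $D_1,D_2,D_3$ below. We drop such errors without comment.

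For every potential, $|U_s(x,y)|\le e^{C|s|-|x-y|}$. We may therefore multiply $\phi_0$ by $\chi(\lambda^3x)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. This increases $n_E$ by at most a constant factor, because
\begin{equation}\label{slow}
Q_E^2(k+\eta\xi)\le C\la\xi\ra\,Q_E^2(k),\qquad \la\xi\ra:=1+|\xi|,
\end{equation}
and because of the majorant property
\begin{equation}\label{maj}
|\widehat f|\le\widehat g\quad\Longrightarrow\quad\|f\|_4\le\|g\|_4 .
\end{equation}
We may then periodize the data and the symbols, and work on a torus of side $L=\lceil\lambda^{-D_3}\rceil$. The free resolvents and the operators $Q_E$ have kernels that decay exponentially on the scale $\eta^{-1}$, so their bounds carry over from $\Z^3$. Sums of explicit functions over the dual lattice differ negligibly from integrals.

Let $\Theta_nf=f(\cdot+n)$. A \emph{mode} is an operator $e^{i\eta\xi x}\Theta_n$. Each $\Op(J)$ is a sum of modes with coefficients decreasing rapidly in $(\xi,n)$. We call such sums \emph{superpositions}, and we allow constants to grow polynomially in $\xi$ and in all lattice shifts. By translation invariance, the expectation of a product of functions of $H$ and one mode is $e^{i\eta\xi x}$ times a Fourier multiplier.

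For a large constant $K$, put
\[
z=E+iK\eta,\qquad R=(H-z)^{-1},\qquad \Delta=\eta+|E-E'|,
\]
where primes refer to a second energy $E'$. We write $Y\prec b$, or $Y=O_\prec(b)$, if the following holds for all $r$ and $\eps>0$: for each fixed $K\ge K_0(r,\eps)$ and small $\lambda$, one has $\|Y\|_{L^r}\le C\lambda^{-\eps}b$, uniformly in sites, momenta, energies and times. This relation is stable under products, under integration, and under maxima over $\lambda^{-C}$ indices. For example, $\|V\|\prec1$.

For functions of $\omega$, the symbols $\nabla$ and $\partial_x$ denote derivatives in $\omega$ and $\omega_x$. The derivative in the direction of a real potential $W$ with $\|W\|_2=1$ is denoted by $D_W$. All estimates involving $W$ include the supremum over $W$.

\subsection{Passage from time to energy}

A \emph{transform} of a function $f_s$, $0\le s\le t$, is $f_E=i\int_0^\infty e^{isz}f_s\,ds$, for any extension of $f$ with $e^{-K\eta s}f_s\in L^2(\R_+)$. For instance, $R\phi_0$ is a transform of $\phi$. For all choices of transforms, Plancherel's theorem gives
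\begin{gather}
\int_0^t|f_s|^2ds\le C\int|f_E|^2dE,\qquad
\int_0^tf_{t-s}\,g_s\,ds=-\frac1{2\pi}\int e^{-itz}f_Eg_E\,dE,\label{pl}\\
\int_0^tc(\eta s)\bar f_sg_s\,ds=\iint\beta(E-E')\bar f_Eg_{E'}\,dE\,dE',\qquad|\beta|\le C\|c\|_{C^1}\Delta^{-1}.\label{pl2}
\end{gather}
The vector $\phi_s$ differs negligibly from its average over an adjacent subinterval of $[0,t]$ of length $\lambda^{D_1}$. Hence, for any transform $u_E$ of $\phi$,
\begin{equation}\label{inv}
\phi_s=\int\beta_s(E)\,u_E\,dE,\qquad|\beta_s(E)|\le C\min\{1,\lambda^{-D_1}|E|^{-1}\}.
\end{equation}
Since $\|R\|\prec\eta^{-1}\la E\ra^{-1}$, all energy integrals may be restricted to $|E|\le\lambda^{-D_2}$, and we do so. Then
\begin{equation}\label{schur}
\int\Delta^{-1}dE'\prec1,\qquad\int\|Q_Ef\|_2^2\,dE\prec\|f\|_2^2 .
\end{equation}
In particular, the kernel $\Delta^{-1}$ has norm $\prec1$ on $L^2(dE)$.

\subsection{The first two derivatives of $Z$}

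Let $A=\Op(J)$ and $\psi_s=U_{s-t}A\phi_t$. We call $w_E$ a \emph{backward transform} of $\psi$ if $\bar w_E$ is a transform of $s\mapsto\bar\psi_{t-s}$. One example is
\[
w_E^0=R^*A\phi_t .
\]
Duhamel's formula gives $D_W\phi_s=-i\lambda\int_0^sU_{s-s'}W\phi_{s'}\,ds'$, and
\begin{align*}
D_WZ&=2\lambda\im\int_0^t\la\psi_s,W\phi_s\ra\,ds,\\
D_W^2Z&=2\la D_W\phi_t,AD_W\phi_t\ra+4\lambda\im\int_0^t\la\psi_s,WD_W\phi_s\ra\,ds .
\end{align*}
The function $D_W\phi$ has the transform $-\lambda RWu_E$. By \eqref{pl},
\begin{equation}\label{grad}
|\nabla Z|\le C\lambda\int\|w_E\|_4\|u_E\|_4\,dE,
\end{equation}
and $|\la f,D_W\phi_t\ra|\le C\lambda\int|\la f,RWu_E\ra|\,dE$ for every $f$. By Lemma \ref{lemR}, $R=Q_EY_EQ_E$ with $\sup_E\|Y_E\|\prec1$. Using \eqref{pl} and \eqref{schur}, we conclude that
\begin{equation}\label{hess}
|D_W^2Z|\le O_\prec(\eta)\int\|Q_EWu_E\|_2\big(\|Q_EWu_E\|_2+\|Q_EWw_E\|_2\big)\,dE .
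\end{equation}
Both \eqref{grad} and \eqref{hess} hold for any transform $u$ of $\phi$ and any backward transform $w$ of $\psi$. With $\kappa_E=1+\|Q_E\|_{2\to4}$, H\"older's inequality and duality give
\begin{equation}\label{QW}
\|Q_EWf\|_2\le\min\{\kappa_E\|f\|_4,\ \lambda^{-1}\|f\|_\infty\}.
\end{equation}

\subsection{Conclusion}

Take $u_E=R\phi_0$ and $w_E=w_E^0$, and insert \eqref{inv} for $\phi_t$. By \eqref{sand}, translation invariance, \eqref{slow} and \eqref{maj},
\[
\|\E u_E\|_4\prec n_E,\qquad\|\E[R^*AR']\phi_0\|_4\prec(n_E+n_{E'})\Delta^{-1}.
\]
Lemma \ref{lemM} and \eqref{schur} therefore give $\int(\|u_E\|_4^2+\|w_E\|_4^2)\,dE\prec\cN$. Since $\kappa_E\prec\lambda^{-1/4}$ by Lemma \ref{lemF}, we obtain
\begin{equation}\label{ZZ}
|\nabla Z|\prec\lambda\cN,\qquad\|\nabla^2Z\|\prec\lambda^{3/2}\cN .
\end{equation}
The two estimates of the theorem follow from Lemma \ref{lemG}(a) and (d).

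It remains to bound $\cN$. In general, $n_E\le\kappa_E\|Q_E\phi_0\|_2$. If $\widehat\phi_0$ is bounded, then $n_E\le C\|Q_E^2\delta_0\|_4\prec\la E\ra^{-1}$. For a linear phase, \eqref{slow} and the Hausdorff--Young inequality give $n_E\le C\eta^{3/4}(\eta+|E-E_0|)^{-1}$. These bounds imply the three assertions about $\cN$. \qed

\section{Main Lemmata}\label{sec4}

The lemmata in this section are proved in Sections \ref{sec8}--\ref{sec10}. All functions of $\omega$ that occur have polynomially bounded derivatives. Let $\omega^\rho=\rho\omega+\sqrt{1-\rho^2}\,\omega'$, where $\omega'$ is an independent copy of $\omega$. For a random vector $\zeta$, put
\[
\nabla^*\zeta=\sum_x\big(\omega_x\zeta(x)-\partial_x\zeta(x)\big).
\]
Covariances are bilinear, without complex conjugation.

\begin{lemma}\label{lemG}
\begin{enumerate}
\item[(a)] For scalar $F$ and $r\ge2$, $\|F-\E F\|_{L^r}\le C\sqrt r\,\||\nabla F|\|_{L^r}$.
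\item[(b)] Let $F$ be a matrix of size at most $\lambda^{-C}$. If $\sum_x(\partial_xF)^*\partial_xF$ and $\sum_x\partial_xF(\partial_xF)^*$ have norm $\prec b^2$, then $\|F-\E F\|\prec b$.
\item[(c)] One has $\E\nabla^*\zeta=0$, and
\begin{align*}
\Cov(F,F')&=\int_0^1\E\sum_x(\partial_xF)(\omega)\,(\partial_xF')(\omega^\rho)\,d\rho,\\
\E[\nabla^*\zeta\,\nabla^*\zeta']&=\E\sum_x\zeta(x)\zeta'(x)+\E\sum_{x,y}\partial_y\zeta(x)\,\partial_x\zeta'(y).
\end{align*}
\item[(d)] For real $F$ and $r\ge2$, with the operator norm of the Hessian on the right,
\[
d_r\big(F-\E F,N(0,\Var F)\big)\le C_r\big\|\|\nabla^2F\|\big\|_{L^r}.
\]
\end{enumerate}
\end{lemma}

Let $G_z(x-y)$ be the kernel of $(H_0-z)^{-1}$ on $\Z^3$, and let
\[
\Pi_{EE'}(q)=\int Q_E^2(k)\,Q_{E'}^2(k+q)\,dk .
\]

\begin{lemma}\label{lemF}
\begin{enumerate}
\item[(a)] Uniformly in $x$, the function $z\mapsto G_z(x)$ is bounded and $\frac12$-H\"older continuous on the closed upper half plane. Moreover,
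\[
\|Q_E\|_{2\to\infty}+\|Q_E^2\delta_0\|_4\prec1,\qquad\kappa_E\prec\lambda^{-1/4}.
\]
\item[(b)] $\Pi_{EE'}(q)\prec\lambda^{-1}(\eta+\operatorname{dist}(q,\{0,\bpi\}))^{-1/2}$. If $\im z_1,\im z_2\ge\eta$ and $|q|\le1$, then
\[
\Big|\int\frac{e^{ink}\,dk}{(e(k)-z_1)(e(k+q)-z_2)}\Big|\prec\lambda^{-1}.
\]
\item[(c)] For $E,E'$ in a compact subset of $(0,1)$, one has $\kappa_E\prec1$ and $\Pi_{EE'}(q)\prec(\Delta+|q|)^{-1}$.
\end{enumerate}
\end{lemma}

Put $\theta(z)=\E R_{00}$, $\tilde z=z+\eta\theta(z)$ and $M=(H_0-\tilde z)^{-1}$. Let $m$ be the Fourier multiplier $\E R$.

\begin{lemma}\label{lemR}
Let $A$ be a mode, $\cT=R^*AR'$ and $Q=Q_E+Q_{E'}$. Then
\begin{equation}\label{sand}
\sup_E\|Q_E^{-1}RQ_E^{-1}\|\prec1,\qquad\|Q\lambda VQ\|\prec1,\qquad\|Q^{-1}\cT Q^{-1}\|\prec\Delta^{-1}.
\end{equation}
Furthermore, $|\theta|\le C$, so that $|M|$ is comparable to $Q_E^2$, and
\begin{equation}\label{local}
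\|R\delta_x\|_4\prec1,\qquad|R_{xy}-G_{E+i0}(x-y)|\prec\lambda,\qquad|m-M|\prec\lambda\eta\,Q_E^4 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lemM}
Let $\varphi_E,\varphi'_E$ be deterministic vectors of norm at most $\lambda^{-C}$. Put
\[
u_E=R\varphi_E,\qquad w_E=R^*\Big(\Op(J)\int\beta_t(E')u_{E'}\,dE'+\varphi'_E\Big).
\]
Then for $2\le p\le\infty$, up to negligible errors,
\[
\|u_E\|_p\prec\|\E u_E\|_p,\qquad\|w_E\|_p\prec\|\E w_E\|_p+\int\|\E u_{E'}\|_p\,\Delta^{-1}dE' .
\]
\end{lemma}

A superscript $\#$ denotes an optional complex conjugation, chosen independently at each occurrence. A product of two factors is \emph{mixed} if exactly one of them is conjugated, and \emph{pure} otherwise. A \emph{bubble} is a matrix of the form
\[
P_{xy}=\eta\,R^\#_{x+n_1,y+n_2}(\omega)\,R'^{\#}_{x+n_3,y+n_4}(\omega^\rho).
\]
Its expectation is a Fourier multiplier, which we denote by $\varpi(q)$.

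\begin{lemma}\label{lemP}
Let $\kappa=\kappa_E+\kappa_{E'}$. Every bubble satisfies
\[
\|P\|\prec1,\qquad\|P-\E P\|\prec\lambda\kappa,\qquad|\varpi(q)|\prec\eta\,\Pi_{EE'}(q).
\]
If $P$ is pure and $\rho=1$, then also $|\varpi(q)|\prec\lambda\kappa$ for $|q|\le1$.
\end{lemma}

\section{A Langevin identity}

We refer to the data of Theorem \ref{thm2} as case (C), and to those of Theorem \ref{thm3} as case (L).

\subsection{Bounds at fixed energy}

In case (L), put $\mu_E=(\eta+|E-E_0|)^{-1}$. In case (C), choose compact intervals $I_0$ and $I\subset(0,1)$ such that $e(\nabla S(\supp h))$ lies in the interior of $I_0$, and $I_0$ lies in the interior of $I$. Put $\mu_E=\lambda^{-1}$ on $I$, and $\mu_E=\la E\ra^{-1}$ elsewhere. In both cases,
\[
\int\mu_E^2\,dE\le C\eta^{-1},\qquad\iint\mu_E\mu_{E'}\Delta^{-1}dE\,dE'\prec\eta^{-1}.
\]

We record the properties of the free evolution in case (C). By Poisson summation and stationary phase, $\widehat\phi_0$ is bounded, and it is negligible outside any neighborhood of $\nabla S(\supp h)$.

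Since $S$ and $e$ are strictly convex on the relevant sets, $Y\mapsto Y+\tau v(\nabla S(Y))$ is an embedding near $\supp h$ for each $\tau\ge0$. (For injectivity, take the scalar product of the difference of two images with the difference of their momenta.) So the equation $\partial_\tau S_\tau+e(\nabla S_\tau)=0$, $S_0=S$, has a smooth solution along these rays. It satisfies
\[
\nabla^2S_\tau=\big((\nabla^2S)^{-1}+\tau\nabla^2e\big)^{-1},\qquad\partial_\tau^2S_\tau=v\cdot(\nabla^2S_\tau)v>0 .
\]
By the standard WKB construction \cite{Zw}, $U_s^0\phi_0$ has, up to a negligible error, the form
\begin{equation}\label{form}
f_s(x)=\eta^{3/2}\,\tilde h(\eta s,\eta x;\eta)\,e^{iS_{\eta s}(\eta x)/\eta},\qquad0\le s\le t,
\end{equation}
with $\tilde h$ bounded in $C^\infty$ and supported on the rays. Applying $\Op(b_{\eta s})$ with a smooth symbol preserves this form. Van der Corput's lemma for $E\in I$, and one integration by parts for $E\notin I$, show that every $f$ of the form \eqref{form} satisfies
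\begin{equation}\label{vdc}
\Big\|\int_0^te^{isE}f_s\,ds\Big\|_\infty\le C\lambda^3\mu_E .
\end{equation}

\begin{lemma}\label{lemU}
In both cases, $\phi$ has a transform $u_E=R\varphi_E$, with $\varphi_E$ deterministic and $\|\varphi_E\|_2\le C$, such that
\begin{equation}\label{flat}
\|u_E\|_2\prec\mu_E,\qquad\|u_E\|_4\prec\lambda^{3/2}\mu_E,\qquad\|Q_EWu_E\|_2+\|D_Wu_E\|_2\prec\eta\mu_E .
\end{equation}
In case {\rm(L)}, $\|u_E\|_\infty\prec\lambda^3\mu_E$. In case {\rm(C)}, $u_E=u_E^{(1)}+u_E^{(2)}$ with
\begin{equation}\label{split}
\|u_E^{(1)}\|_\infty\prec\lambda^3\mu_E,\qquad\|u_E^{(2)}\|_2\prec\lambda\mu_E,\qquad\|u_E^{(2)}\|_4\prec\lambda^2\mu_E .
\end{equation}
\end{lemma}

\begin{proof}
In case (L), take $\varphi_E=\phi_0$. Since $|m|\le CQ_E^2$, Lemma \ref{lemM}, \eqref{slow} and the Hausdorff--Young inequality give $\|u_E\|_q\prec\eta^{3/2-3/q}\mu_E$ for $2\le q\le\infty$.

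In case (C), take $\varphi_E=(1-e^{it(\tilde z-H_0)})\phi_0$. The function $\theta$ is analytic with $\im\theta\ge0$. Hence $R\varphi_E-R\phi_0$ is $e^{itz}$ times a function in the Hardy space of $\{\im z>K\eta\}$. By the Paley--Wiener theorem, $u_E$ is a transform of $\phi$. Let $u_E^{(1)}=Rm^{-1}M\varphi_E$ and $u_E^{(2)}=u_E-u_E^{(1)}$. Then
\[
\E u_E^{(1)}=i\int_0^te^{is\tilde z}U_s^0\phi_0\,ds,\qquad
|\widehat{\E u_E^{(1)}}|\le CQ_E^2|\widehat\phi_0|,\qquad
|\widehat{\E u_E^{(2)}}|\prec\lambda\eta\,Q_E^4|\widehat\phi_0| .
\]
Lemma \ref{lemM}, together with \eqref{vdc}, \eqref{maj} and Lemma \ref{lemF}(a), gives \eqref{split} and $\|u_E^{(1)}\|_2\prec\mu_E$. For $E\notin I$ it gives the stronger bound $\|u_E^{(2)}\|_2\prec\lambda^3\mu_E$. The $\ell^4$ bound in \eqref{flat} follows by interpolation.

In both cases, the bound on $Q_EWu_E$ now follows from \eqref{QW}; for $u^{(2)}_E$ with $E\in I$ we use $\kappa_E\prec1$. Finally, $D_Wu_E=-\lambda RWu_E$ and $\lambda\|RQ_E^{-1}\|\prec1$.
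\end{proof}

From now on, $u_E$ is this transform. A \emph{pair} is a function
\begin{equation}\label{pair}
f_{EE'}(x)=e^{i\eta\xi x}\,u_E^\#(x+n)\,u_{E'}^\#(x+n'),
\end{equation}
where the last factor may be evaluated at $\omega^\rho$. By \eqref{flat}, $\|f_{EE'}\|_2\prec\lambda^3\mu_E\mu_{E'}$.

\subsection{The identity}

In case (L), let $g_n$ be the constant $G_{E_0+i0}(n)$. In case (C), let $g_n(E)=\chi(E)G_{E+i0}(n)$, where $0\le\chi\in C_c^\infty(0,1)$ equals $1$ on $I$. These functions are smooth, and $g_n=g_{-n}$. In \eqref{B} we replace $\nu_E$ by the measure with Fourier coefficients $2\im g_n(E)$. This changes nothing on the energy shells that carry $F_0$, and it makes $e^{\tau\cB}$ preserve smooth symbols.

Let $B_s=\Op(e^{(T-\eta s)\cB}J)$ and $b_{n,s}(x)=(B_s)_{x,x+n}$. Define
\begin{equation}\label{zeta}
\zeta=\lambda\int_0^tj_s\,ds,\qquad j_s=i\sum_n(1-\Theta_{-n})\big(b_{n,s}\,\bar\phi_s\,\Theta_n\phi_s\big).
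\end{equation}
The vector $\zeta$ is real. By \eqref{pl2}, it is a superposition of terms
\begin{equation}\label{zetaE}
\lambda(1-\Theta_{-n})\iint\beta(E-E')f_{EE'}\,dE\,dE',\qquad f_{EE'}\text{ a mixed pair}.
\end{equation}
Let $\phi_s^c=e^{i\eta sg_0(H_0)}U_s^0\phi_0$. In case (L), the only \emph{admissible} vector is $\phi_0$. In case (C), a vector of bounded norm is admissible if its Fourier transform is negligible outside $\{e\in I_0\}$.

\begin{lemma}\label{lemL}
One has
\begin{equation}\label{lang}
Z=\la\phi_0,B_0\phi_0\ra+\nabla^*\zeta+\cR,\qquad|\cR|\prec\lambda .
\end{equation}
Moreover, $|\nabla\cR|$ is bounded by $O_\prec(\lambda^3)$ plus a superposition of terms
\begin{equation}\label{rem}
\lambda\iint\|Pf_{EE'}\|_2\,\Delta^{-1}dE\,dE',
\end{equation}
where $f_{EE'}$ is mixed, and $P$ is pure, with $\rho=1$ and both energies equal to $E'$.

For admissible $\varphi,\varphi'$, times $s,s_1,s_2\in[0,t]$, and $b$ either of Schwartz class or equal to $e^{i\xi X+ink}$,
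\begin{equation}\label{two}
\E\la U_{s+s_2}\varphi',\Op(b)U_{s+s_1}\varphi\ra=\E\la U_{s_2}\varphi',\Op(e^{\eta s\cB}b)U_{s_1}\varphi\ra+O_\prec(\lambda).
\end{equation}
Finally, $\|\E\phi_s-\phi_s^c\|_2\prec\lambda$.
\end{lemma}

Since $\la\phi_0,B_0\phi_0\ra=\la J,F_T\ra+O(\eta)$, this proves the assertions about $\E Z$ in Theorems \ref{thm2} and \ref{thm3}.

\begin{proof}
Define $r_{n,s}$ by
\begin{equation}\label{r}
\partial_x\phi_s(x+n)=-\lambda\,(g_n(H_0)\phi_s)(x)+\lambda\,r_{n,s}(x).
\end{equation}
It has the transform $\Gamma_Eu_E$, where $\Gamma_E=g_n(H_0)-\diag(R_{x+n,x})$. We claim that
\begin{equation}\label{rbd}
\int\|\Gamma_Eu_E\|_2^2\,dE\prec1,\qquad\int\|\Gamma_ED_Wu_E\|_2^2\,dE\prec\eta^2 .
\end{equation}
In case (L), \eqref{local} and the H\"older continuity of $G$ give $\|\Gamma_E\|^2\prec\mu_E^{-1}$. So \eqref{rbd} follows from \eqref{flat}.

In case (C), we use $\|\Gamma_E\|\prec1$ for $E\notin I$. For $E\in I$, the bound \eqref{local}, the Lipschitz continuity of $g_n$, and $\|V\|\prec1$ give
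\[
\|\Gamma_Ef\|_2\le O_\prec(\lambda)\|f\|_2+C\|(H-z)f\|_2 .
\]
Here $(H-z)u_E=\varphi_E$, and $\|(H-z)D_Wu_E\|_2\le\lambda\|u_E\|_\infty\prec\eta$ by \eqref{split}. This proves \eqref{rbd}. The first bound in \eqref{rbd} also holds with $R\varphi$ in place of $u_E$, for any admissible $\varphi$. Indeed, $\int\|R\varphi\|_2^2\,dE\le C/\eta$, and $\|R\varphi\|_2\prec\la E\ra^{-1}$ for $E\notin I$ by Lemma \ref{lemM}.

The Schr\"odinger equation gives
\[
\frac d{ds}\la\phi_s,B_s\phi_s\ra=\la\phi_s,(\dot B_s+i[H_0,B_s])\phi_s\ra+\lambda\nabla^*j_s+\lambda\sum_x\partial_xj_s(x).
\]
Insert \eqref{r} into the last sum, and write the symbol of $B_s$ as $a=\sum_na_n(X)e^{ink}$. Shifting $a_n(\eta x)$, or commuting it with $g_n(H_0)$, costs $O(\eta)$. Up to an operator of norm $O(\eta^2)$, the terms without $r$ therefore give the quadratic form with symbol
\[
-i\eta\sum_na_n\big(\bar g_0e^{ink}+g_n-\bar g_n-g_0e^{ink}\big)=\eta\Big(\sum_n2a_n\im g_n-2a\im g_0\Big).
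\]
This is $\eta$ times the collision term of $\cB a$. Also, $i[H_0,B_s]=\eta\Op(v\cdot\nabla_Xa)+O(\eta^2)$. These two contributions cancel $\dot B_s$.

We obtain \eqref{lang} with a remainder $\cR$ made of two parts. The first is $\int_0^t\la\phi_s,\mathcal E_s\phi_s\ra ds$, where $\mathcal E_s$ is deterministic and $\|\mathcal E_s\|\le C\eta^2$. The second is a superposition of terms
\begin{equation}\label{Rterm}
\eta\int_0^tc(\eta s)\la A\phi_s,r_{n,s}\ra\,ds,\qquad A\text{ a mode},
\end{equation}
and of their conjugates. By \eqref{pl} and \eqref{rbd}, $|\cR|\prec\lambda$.

We have $\int_0^t\|D_W\phi_s\|_2^2\,ds\prec\eta$ by \eqref{flat}. Together with \eqref{rbd} and the Schwarz inequality, this bounds all terms of $D_W\cR$ by $O_\prec(\lambda^3)$, except those in which $D_W$ falls on $\Gamma_E$. For these, $D_W\Gamma_E=\lambda\diag((RWR)_{x+n,x})$, and applying \eqref{pl2} to \eqref{Rterm} gives \eqref{rem}.

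The same computation for two different solutions, followed by taking expectations, proves \eqref{two}. It uses only the first bound in \eqref{rbd}. Lastly, Gaussian integration by parts gives
\[
i\partial_s\E\phi_s=(H_0-\eta g_0(H_0))\E\phi_s+\eta\,\E r_{0,s},
\]
and the bound on $\E\phi_s-\phi_s^c$ follows from Duhamel's formula and \eqref{rbd}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We prove that $\Var Z\prec\lambda^6$ and $\|\nabla^2Z\|\prec\lambda^{7/2}$, and then the lower bound on the variance. By Lemma \ref{lemG}(d), these facts imply the theorem.

\subsection{Upper bound on the variance}

By \eqref{lang} and Lemma \ref{lemG}(a), (c),
\begin{equation}\label{var}
\Var Z\le C\big(\E|\nabla\cR|^2+\E\|\nabla\zeta\|_{HS}^2+\|\E\zeta\|_2^2\big).
\end{equation}
We will use the following observation twice. Suppose that operators $P_{EE'}$ have norm $\prec1$ for all $E,E'$, and norm $\prec\lambda$ for $E,E'\in I$. Then $\|P_{EE'}f_{EE'}\|_2\prec\lambda^2\la E\ra^{-1}\la E'\ra^{-1}$ for every pair, and therefore
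\begin{equation}\label{obs}
\lambda\iint\|P_{EE'}f_{EE'}\|_2\,\Delta^{-1}dE\,dE'\prec\lambda^3 .
\end{equation}

\emph{The remainder.} By Lemmata \ref{lemP} and \ref{lemF}(c), a pure bubble with $\rho=1$ and energies in $I$ has norm $\prec\lambda$. Hence \eqref{rem} and \eqref{obs} give $|\nabla\cR|\prec\lambda^3$.

\emph{The Hilbert--Schmidt norm.} Differentiate \eqref{zetaE}, and integrate over the energy of the factor that is not differentiated. Up to shifts and conjugation, $\partial_y\zeta(x)$ is a superposition of kernels
\begin{equation}\label{kern}
\eta\int\overline{\tilde u_E(x)}\,R_{xy}\,u_E(y)\,dE,\qquad
\|\tilde u_E\|_4\le C\int\|u_{E'}\|_4\,\Delta^{-1}dE'\prec\lambda^{1/2}.
\end{equation}
The matrix $|R_{xy}|^2$ has norm $\prec\eta^{-1}$. Thus the integrand has Hilbert--Schmidt norm at most $O_\prec(\lambda^{-1})\|\tilde u_E\|_4\|u_E\|_4$, and the energies $E\notin I$ contribute $O_\prec(\lambda^3)$.

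For $E\in I$ we need cancellation between energies. Given a family $f=(f_E)$, let $\mathcal F_f:\ell^2\to L^2(I;\ell^2)$ map $g$ to $(Q_E(f_Eg))_E$. The operator $\mathcal F_f^*\mathcal F_f$ has the kernel $\int_I\bar f_E(x)(Q_E^2)_{xy}f_E(y)\,dE$, and the kernel $(Q_E^2)_{xy}(Q_{E'}^2)_{xy}$ has the symbol $\Pi_{EE'}$. Consequently, the fourth Schatten norm satisfies
\[
\|\mathcal F_f\|_{S_4}^4=\|\mathcal F_f^*\mathcal F_f\|_{HS}^2
\le\iint_{I^2}\sup_q\Pi_{EE'}(q)\,\|f_E\|_4^2\,\|f_{E'}\|_4^2\,dE\,dE' .
\]
By Lemma \ref{lemF}(c), this is $\prec\lambda^2$ for $f=u$ and for $f=\tilde u$. The part of \eqref{kern} with $E\in I$ equals $\eta\,\mathcal F_{\tilde u}^*Y\mathcal F_u$, where $Y$ acts at energy $E$ as $Q_E^{-1}RQ_E^{-1}$. By \eqref{sand} and H\"older's inequality for Schatten norms, its Hilbert--Schmidt norm is $\prec\eta\lambda$. So $\|\nabla\zeta\|_{HS}\prec\lambda^3$.

\emph{The mean of $\zeta$.} In \eqref{zetaE}, split $\E f_{EE'}$ into a covariance and a product of means. By Lemma \ref{lemG}(c), the covariance is $e^{i\eta\xi x}\int_0^1\E[Pf]\,d\rho$, with a bubble $P$ and a pair $f$. For $E,E'\in I$, Lemmata \ref{lemP} and \ref{lemF}(c) give
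\[
\|(1-\Theta_{-n})e^{i\eta\xi x}P\|\prec\lambda+\sup_q\,(|q|+\eta)\,\eta\,\Pi_{EE'}(q)\prec\lambda .
\]
By \eqref{obs}, the covariances contribute $O_\prec(\lambda^3)$ to $\E\zeta$.

The products of means give \eqref{zeta} with $\E\phi_s$ in place of $\phi_s$. Suppose first that we put $\phi_s^c$ there. Since $\phi^c$ has the form \eqref{form}, the product $b_{n,s}\bar\phi_s^c\Theta_n\phi_s^c$ is $\eta^3$ times a smooth, compactly supported function of $\eta x$. So $\|j_s\|_2\le C\eta^{5/2}$, and the contribution is $O(\lambda^4)$.

To estimate the difference, write $[f](x)=(\int_0^t|f_s(x)|^2ds)^{1/2}$. Put $\gamma_0=[\E\phi-\phi^c]$ and $\gamma=[\E\phi]+[\phi^c]$. The difference is bounded in $\ell^2$ by a superposition of the quantities $\lambda\|\gamma_0\,\Theta_n\gamma\|_2$. Lemma \ref{lemL} gives $\|\gamma_0\|_2\prec1$. By \eqref{split} and \eqref{pl}, $\gamma_0\le\gamma\le\gamma_1+\gamma_2$ with
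\[
\|\gamma_1\|_\infty\prec\eta,\qquad\|\gamma_2\|_2\prec1,\qquad\|\gamma_2\|_4\prec\lambda .
\]
Hence
\[
\|\gamma_0\,\Theta_n\gamma\|_2\le\|\gamma_1\|_\infty\big(\|\gamma_0\|_2+\|\gamma_2\|_2\big)+\|\gamma_2\|_4^2\prec\eta .
\]
We conclude that $\|\E\zeta\|_2\prec\lambda^3$. By \eqref{var}, $\Var Z\prec\lambda^6$.

\subsection{The Hessian}

We construct a backward transform $w$ of $\psi$ with
\begin{equation}\label{wbd}
\int\kappa_E^{-2}\|w_E\|_4^2\,dE\prec\lambda .
\end{equation}
Since $\int\kappa_E^4\mu_E^2\,dE\prec\eta^{-1}$, the bounds \eqref{hess}, \eqref{QW} and \eqref{flat} then give
\[
\|\nabla^2Z\|\prec\eta^2+\eta^2\,\eta^{-1/2}\lambda^{1/2}\prec\lambda^{7/2}.
\]

The transform $w^0$ is not suitable, because the wave may focus at negative times. Write $\E w_E^0=y_E+y_E^-$, where the two terms come from $\E\psi_s$ with $0\le s\le t$ and with $s<0$, respectively. Put
\[
w_E=w_E^0-R^*(\E R^*)^{-1}y_E^- .
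\]
For fixed $\omega$ and $\lambda$, the function $R(\E R)^{-1}$ is bounded and analytic in $\{\im z\ge K\eta\}$, since $\im m>0$ and $zm\to-1$ at infinity. By the Paley--Wiener theorem, $w$ is a backward transform of $\psi$. Its mean is $y_E$. In view of Lemma \ref{lemM} and \eqref{flat}, it suffices to prove \eqref{wbd} for $y_E$.

Let $d_s=\E\psi_s-B_s\phi_s^c$. By translation invariance, $\widehat d_s$ is negligible outside $\{e\in I_0\}$. For admissible $\varphi'$, \eqref{two} gives
\[
\la\varphi',\E\psi_s\ra=\E\la U_{t-s}\varphi',\Op(J)U_t\phi_0\ra=\la\varphi',B_s\E\phi_s\ra+O_\prec(\lambda).
\]
Therefore $\|d_s\|_2\prec\lambda$.

Next, $(i\partial_s-H_0)\E\psi_s=\lambda\E[V\psi_s]$ has the backward transform
\[
\lambda\E[\omega_xw_E^0(x)]=-\eta\,\E\Big[\bar R_{xx}w_E^0(x)+\int\beta_t(E')\,(R^*\Op(J)R')_{xx}\,u_{E'}(x)\,dE'\Big].
\]
By \eqref{sand}, the two diagonal entries here are $\prec1$ and $\prec\Delta^{-1}$. So this function has norm $\prec\lambda$ in $L^2(dE;\ell^2)$. Also $\|(i\partial_s-H_0)B_s\phi_s^c\|_2\le C\eta$. Hence $\int_0^t\|(i\partial_s-H_0)d_s\|_2^2\,ds\prec\eta$.

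Let $d_E$ be the backward transform of $d$, extended by zero. Plancherel's theorem gives $\int\|d_E\|_2^2\,dE\prec1$. After an integration by parts, $(H_0-\bar z)d_E$ is the sum of boundary terms of norm $\prec\lambda$ and a function of norm $\prec\lambda$ in $L^2(dE;\ell^2)$. For $|E|\le10$ we use
\[
\kappa_E^{-2}\|d_E\|_4^2\le\|Q_E^{-1}d_E\|_2^2\le\|d_E\|_2\,\|(H_0-\bar z)d_E\|_2 .
\]
For $|E|>10$ we use $\|d_E\|_4\le C|E|^{-1}\|(H_0-\bar z)d_E\|_2$. This proves \eqref{wbd} for $d_E$.

Finally, $y_E-d_E$ comes from $B_s\phi_s^c$, which has the form \eqref{form}. Its sup norm is at most $C\lambda^3\mu_E$ by \eqref{vdc}, and its norm in $L^2(dE;\ell^2)$ is at most $C\lambda^{-1}$. Thus $\int\|y_E-d_E\|_4^2\,dE\le C\lambda$, and \eqref{wbd} is proved.

\subsection{Lower bound on the variance}

Let $\Psi_\lambda(\alpha)=\E Z(\alpha\omega)$ for $\frac12\le\alpha\le2$. The preceding estimates are uniform when $V$ is replaced by $\alpha V$. So $\Psi_\lambda=\Psi+O_\prec(\lambda)$, and $\Psi$ is smooth.

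By \eqref{inv}, $Z=\iint\bar\beta_t(E)\beta_t(E')\la\phi_0,\cT\phi_0\ra\,dE\,dE'$ with $\cT=R^*\Op(J)R'$. The error in this formula remains negligible after two derivatives in $\alpha$. We have
\[
\partial_\alpha\cT=-R^*\lambda V\cT-\cT\lambda VR' .
\]
Differentiating once more and using \eqref{sand}, we get $\|Q^{-1}(\partial_\alpha^2\cT)Q^{-1}\|\prec\Delta^{-1}$. By \eqref{schur}, $|\Psi_\lambda''|\prec1$. Difference quotients with step $\lambda^{1/2}$ now show that $\Psi_\lambda'(1)\to\Psi'(1)$.

On the other hand, $\Psi_\lambda'(1)=\sum_x\E[\omega_x\partial_xZ]$. Since $h$ has compact support, the sites with $|x|>C/\eta$ contribute negligibly. Integration by parts and the Schwarz inequality give
\[
|\Psi_\lambda'(1)|=\Big|\Cov\Big(Z,\sum_{|x|\le C/\eta}\omega_x^2\Big)\Big|+o(1)\le C\lambda^{-3}\sqrt{\Var Z}+o(1).
\]
This proves the lower bound if $\Psi'(1)\ne0$.

It remains to see that the linear functional $J\mapsto\Psi'(1)$ is not zero. It is given by a finite signed measure. Consider the graph of $\nabla S_T$ over the rays from $\supp h$. A Boltzmann path whose last collision occurs at $(\tau,X)$ ends on this graph only if its outgoing momentum is $\nabla S_\tau(X)$. This has probability zero. So the Boltzmann solution gives the graph the mass
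\[
\int|h(Y)|^2\exp\big(-\alpha^2T\,\nu_{e(\nabla S(Y))}(\Tor^3)\big)\,dY,
\]
whose derivative in $\alpha$ is strictly negative. \qed

\section{Proof of Theorem \ref{thm3}}

By \eqref{ZZ}, every linear combination of the variables $Z(J,T)$ has Hessian $\prec\lambda^{5/2}$. By Lemma \ref{lemG}(d), it remains to compute the covariance and to prove the positivity criterion. We may assume $T'\le T$.

\subsection{Reduction to a local quantity}

We claim that
\begin{equation}\label{small}
\|Pf_{EE'}\|_2\prec\lambda^{7/2}\mu_E\mu_{E'}
\end{equation}
if the pair $f=f_{EE'}$ is pure, and also if $f$ is mixed and $P$ is pure with $\rho=1$. The energies of $P$ are arbitrary.

Since $\|P-\E P\|\prec\lambda^{3/4}$, it suffices to bound $\varpi\widehat f$ in $L^2$. By Lemmata \ref{lemP} and \ref{lemF}(b), $|\varpi|\prec\lambda^{1/2}$ outside the balls of radius $\lambda$ around $0$ and $\bpi$. In the second case of the claim, this bound also holds on the ball around $0$.

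By translation invariance and the decay of $\widehat h$, the function $\E\widehat f$ is negligible away from $0$ if $f$ is mixed, and away from $\pm2p$ if $f$ is pure. Since $2p\notin\{0,\bpi\}$, it is negligible on the remaining balls. Moreover, $|\widehat f(q)-\E\widehat f(q)|\prec\eta\mu_E\mu_{E'}$ by \eqref{flat} and Lemma \ref{lemG}(a). The balls have volume $O(\lambda^3)$, so \eqref{small} follows.

From \eqref{rem} and \eqref{small} we get $|\nabla\cR|\prec\lambda^{5/2}$. Next, let $f$ and $f'$ be mixed pairs. Since $\partial_yu_E(x)=-\lambda R_{xy}u_E(y)$, the sum $\sum_{x,y}\partial_yf(x)\,\partial_xf'(y)$ consists of four terms $\sum_xf_1(x)(Pf_2)(x)$, with pairs $f_1,f_2$. If the two differentiated factors have the same conjugation, then $P$ is pure and $f_2$ is mixed. Otherwise $f_2$ is pure. So \eqref{small} applies to each term, and \eqref{zetaE} gives
\[
\Big|\sum_{x,y}\partial_y\zeta(x)\,\partial_x\zeta'(y)\Big|\prec\lambda^2\,\lambda^3\,\lambda^{7/2}\,\eta^{-2}=\lambda^{9/2},
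\]
where $\zeta'$ belongs to $(J',T')$. Also $\|\zeta\|_2\prec\lambda^2$. By \eqref{lang} and Lemma \ref{lemG},
\begin{equation}\label{red}
\Cov\big(Z(J,T),Z(J',T')\big)=\E\sum_x\zeta(x)\zeta'(x)+O_\prec(\lambda^{9/2}).
\end{equation}

\subsection{Local statistics of the wave}

Normalize the wave by
\[
\Phi_\tau=\eta^{-3/2}e^{is(E_0-\eta\re g_0)}\phi_s,\qquad s=\tau/\eta .
\]
Since $\int\mu_E\,dE\prec1$, formula \eqref{inv} gives $\|\Phi_\tau\|_\infty\prec1$. For deterministic functions of $x$, we write $f\approx f'$ if $\eta^{3/2}\|f-f'\|_2\prec\lambda^{1/2}$. We claim that
\begin{equation}\label{mom}
\begin{gathered}
\E\Phi_\tau(x)\approx h_\tau(\eta x)e^{ipx},\qquad\Cov\big(\Phi_\tau(x+n),\Phi_{\tau'}(x)\big)\approx0,\\
\E\big[\Phi_\tau(x+n)\overline{\Phi_{\tau'}(x)}\big]\approx\int e^{ink}F_{\tau,\tau'}(\eta x,dk).
\end{gathered}
\end{equation}
The first relation follows from the last assertion of Lemma \ref{lemL}, the identity $\sigma=2\im g_0$, and Taylor expansion of $e$ at $p$. For the second, Lemma \ref{lemG}(c) expresses $\Cov(u_E(x+n),u_{E'}(x))$ as $\int_0^1\E(Pf)(x)\,d\rho$ with a pure pair $f$. We then use \eqref{small} and \eqref{inv}.

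For the third relation, we may assume $\tau\le\tau'$. Apply \eqref{two} with $s=\tau/\eta$, $s_1=0$ and $s_2=(\tau'-\tau)/\eta$, and use the first relation. This gives
\[
\eta^3\sum_xe^{i\eta\xi x}\,\E\big[\Phi_\tau(x+n)\overline{\Phi_{\tau'}(x)}\big]=\iint e^{i\xi X+ink}F_{\tau,\tau'}(X,dk)\,dX+O_\prec(\lambda).
\]
The sum and the integral both decrease rapidly in $\xi$, the sum by translation invariance and the decay of $\widehat h$. Plancherel's theorem now gives the third relation.

The field $\Phi$ is also locally close to Gaussian. Indeed, by \eqref{sand}, \eqref{local} and \eqref{flat},
\[
|D_W^2u_E(x)|=2\eta\,|(RWRWu_E)(x)|\le2\eta\,\|R\delta_x\|_4\,\|RWu_E\|_4\prec\lambda^{3+3/4}\mu_E .
\]
Apply Lemma \ref{lemG}(d), through \eqref{inv}, to real linear combinations of the real and imaginary parts of four values of $\Phi$. By polarization, all joint cumulants of orders three and four are $\prec\lambda^{3/4}$.

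Now fix shifts $n_1,\dots,n_4$ and put $x_i=x+n_i$. Wick's formula and \eqref{mom} give
\begin{multline*}
\E\big[\bar\Phi_\tau(x_1)\Phi_\tau(x_2)\bar\Phi_{\tau'}(x_3)\Phi_{\tau'}(x_4)\big]\\
=\iint e^{ik(n_2-n_3)-ik'(n_1-n_4)}F_{\tau,\tau'}(\eta x,dk)\,\overline{F_{\tau,\tau'}(\eta x,dk')}+\Upsilon+\text{error}.
\end{multline*}
Here $\Upsilon$ is the product of the two equal-time correlations, minus the product of the four means, all in the limiting form \eqref{mom}. The error is $O_\prec(\lambda^{1/2})$ after summation against $\eta^3$ times a Schwartz function of $\eta x$.

Insert this into \eqref{red}, using \eqref{zeta}. The coefficients $b_{n,s}$ may be frozen at $X=\eta x$, with relative error $O(\eta)$. The term $\Upsilon$ is unchanged when $n_1$ and $n_2$ are shifted together, so it is annihilated by the difference $1-\Theta_{-n}$ in \eqref{zeta}. In the main term, the two sums over $n$ produce the factors $i(a_\tau(X,k)-a_\tau(X,k'))$ and $i(a'_{\tau'}(X,k')-a'_{\tau'}(X,k))$. The powers of $\lambda$ combine to $\lambda^2\eta^{-2}\eta^6\eta^{-3}=\lambda^4$. This proves the covariance formula.

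\subsection{Positivity}

Iterating \eqref{F} expresses the density of $F_{\tau,\tau'}$ with respect to $\delta_p+\nu$ as a sum of kernels that are positive semidefinite in $(\tau,\tau')$. By Schur's product theorem, each resulting term of $\cC(J,T;J,T)$ is nonnegative. We keep the terms with no collision in one factor and exactly one in the other:
\begin{multline*}
\cC(J,T;J,T)\ge2\int dX\int\nu(dk)\int_0^Tdu\,e^{-\sigma u}\\
\times\Big|\int_u^T\big(a_\tau(X,k)-a_\tau(X,p)\big)\,\overline{h_\tau(X)}\,h_{\tau-u}(X-uv(k))\,d\tau\Big|^2 .
\end{multline*}
If the left side is zero, then by continuity the inner integral vanishes for all $X$, all $u$ and all $k\in\supp\nu$. Dividing by $T-u$ and letting $u\to T$ contradicts \eqref{pos}. \qed

\section{Proof of Lemmata \ref{lemG} and \ref{lemF}}\label{sec8}

\begin{proof}[Proof of Lemma \ref{lemG}]
Pisier's inequality \cite{Pi} states that, for any norm,
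\[
\E\|F-\E F\|^r\le(\pi/2)^r\,\E\Big\|\sum_x\omega'_x\,\partial_xF(\omega)\Big\|^r .
\]
This gives (a). For (b), take the Schatten norm $S_r$ with $r$ large. The noncommutative Khintchine inequality \cite{LP} bounds the $L^r(S_r)$ norm of $\sum\omega'_xF_x$ by $C_r$ times the sum of the $S_r$ norms of $(\sum F_x^*F_x)^{1/2}$ and $(\sum F_xF_x^*)^{1/2}$. Passing to operator norms costs $\lambda^{-C/r}$. The identities in (c) are standard; see \cite{NP}.

For (d), write $\omega=\mathsf B_1$ with a standard Brownian motion $\mathsf B$. Then
\[
F-\E F=\int_0^1y_\tau\cdot d\mathsf B_\tau=\int_0^1|y_\tau|\,d\mathsf b_\tau,\qquad y_\tau=\E[\nabla F(\mathsf B_1)\mid\mathsf B_\tau].
\]
Here $d\mathsf b=|y|^{-1}y\cdot d\mathsf B$, with a fixed unit vector in place of $|y|^{-1}y$ where $y=0$. By L\'evy's theorem, $\mathsf b$ is a real Brownian motion. So $N=\int_0^1\E|y_\tau|\,d\mathsf b_\tau$ is a centered Gaussian.

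As a function of $\mathsf B_\tau$, the quantity $|y_\tau|$ has gradient at most $\E[\|\nabla^2F\|\mid\mathsf B_\tau]$. The Burkholder--Davis--Gundy inequality and (a) give
\[
\|F-\E F-N\|_{L^r}\le C_r\sup_\tau\big\||y_\tau|-\E|y_\tau|\big\|_{L^r}\le C_r\big\|\|\nabla^2F\|\big\|_{L^r}.
\]
The same quantity bounds the difference of the standard deviations of $F$ and $N$. This proves (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemF}]
We use the elementary inequality
\begin{equation}\label{dy}
Q_E^2\le C+C\sum_{\eta\le2^{-j}\le1}\im\,(e-E-i2^{-j})^{-1}.
\end{equation}

(a) In terms of Bessel functions, $|U_s^0(x,0)|=\prod_j|\mathsf J_{x_j}(s)|$. We use the classical uniform bound $|\mathsf J_n(s)|\le Cs^{-1/4}|s-|n||^{-1/4}$. By H\"older's inequality with three equal exponents,
\[
\int_\ell^{2\ell}|U_s^0(x,0)|\,ds\le C\ell^{-1/2}.
\]
Summing over dyadic $\ell$ in $G_z=i\int_0^\infty e^{isz}U_s^0\,ds$ proves boundedness and H\"older continuity.

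The dyadic piece $G^\ell=\int_\ell^{2\ell}e^{isz}U_s^0\,ds$ satisfies $\|G^\ell\|_{1\to\infty}\le C\ell^{-1/2}$ and $\|G^\ell\|_{2\to2}\le\ell$. It also satisfies $\|G^\ell\delta_0\|_2^2\le C\ell$, since $U_s^0(0,0)$ is integrable in $s$. By interpolation,
\[
\|G^\ell\|_{4/3\to4}\le C\ell^{1/4},\qquad\|G^\ell\delta_0\|_4\le C .
\]
If $\im z\ge\eta$, all these bounds gain a factor $e^{-\eta\ell}$. Now sum over $\ell$, and use \eqref{dy}, \eqref{maj} and $\|Q_E\|_{2\to q}^2=\|Q_E^2\|_{q'\to q}$.

(b) For real $s,s'$,
\[
\Big|\int e^{ink-ise(k)-is'e(k+q)}dk\Big|=\prod_j\big|\mathsf J_{n_j}(|s+s'e^{iq_j}|)\big|\le C\la n\ra^C\prod_j\la s+s'e^{iq_j}\ra^{-1/2}.
\]
Each number $|s+s'e^{iq_j}|$ is at least $||s|-|s'||$. The largest is at least $c(|s|+|s'|)d$, where $d=|q-\bpi|$ if $ss'\ge0$, and $d=|q|$ otherwise. Finally,
\[
\iint e^{-\eta(|s|+|s'|)}\la|s|-|s'|\ra^{-1}\la(|s|+|s'|)d\ra^{-1/2}\,ds\,ds'\prec\eta^{-1/2}(\eta+d)^{-1/2}.
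\]
With \eqref{dy}, this proves the first bound. In the second bound, only $s,s'\ge0$ occur.

(c) The function $e$ has positive definite Hessian on $(-\frac\pi2,\frac\pi2)^3$, which contains $\{e<1\}$. So its level surfaces at energies in $(0,1)$ have nonvanishing curvature. The Stein--Tomas theorem \cite{St} gives $\|(\widehat f\,\nu_{E''})^\vee\|_4\le C\|\widehat f\|_{L^2(\nu_{E''})}$, locally uniformly in $E''\in(0,1)$. Integrating over $E''$ near $E$ and using the Schwarz inequality, we get $\kappa_E\prec1$.

For $\Pi$, choose $e_*<1$ above the given compact set. The momenta with $e(k)>e_*$ or $e(k+q)>e_*$ contribute $O_\prec(1)$. For the others, $k$ and $k+q$ lie in a cube $[-b,b]^3$ with $b<\pi/2$. In the coordinates $y_j=\sin(k_j+q_j/2)$,
\[
e(k+q)-e(k)=2\sum_j\sin(\tfrac{q_j}2)\,y_j,\qquad
e(k+q)+e(k)=6-2\sum_j\cos(\tfrac{q_j}2)\sqrt{1-y_j^2}.
\]
The first function is linear, with gradient comparable to $|q|$. The second is uniformly convex on each level plane of the first. A uniformly convex function on a convex planar domain has a bounded density, as one sees in polar coordinates around its minimum. So the joint density of $(e(k),e(k+q))$ is at most $C/|q|$, and $\Pi_{EE'}(q)\prec|q|^{-1}$.

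If $|q|\le\Delta/4$, then $|e(k)-E-i\eta|+|e(k+q)-E'-i\eta|\ge c\Delta$, and hence $\Pi_{EE'}(q)\prec\Delta^{-1}$. The two bounds together give (c).
\end{proof}

\section{Proof of Lemmata \ref{lemR} and \ref{lemM}}

\subsection{The bounds \eqref{sand}}

For a positive multiplier $Q$ and $F=\lambda QVQ$, one has $\sum_x(\partial_xF)^2=\eta(Q^2)_{00}Q^2$. The second bound in \eqref{sand} therefore follows from Lemma \ref{lemG}(b).

Let $\eta_1=\lambda^{-\eps}\eta$, $z_1=E+i\eta_1$, $Q_1=|H_0-z_1|^{-1/2}$ and $R_1=(H-z_1)^{-1}$. The same argument gives $\|\lambda Q_1VQ_1\|\prec\lambda^{\eps/2}$. Outside an event of negligible probability, a Neumann series then gives $\|Q_1^{-1}R_1Q_1^{-1}\|\le2$. By the Ward identity $R_1^*R_1=R_1R_1^*=\eta_1^{-1}\im R_1$, both $\|R_1Q_1^{-1}\|^2$ and $\|Q_1^{-1}R_1\|^2$ are at most $2/\eta_1$. Now $Q_E^{-1}\le Q_1^{-1}$, and
\[
R=R_1+(z-z_1)R_1^2+(z-z_1)^2R_1RR_1 .
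\]
So $\|Q_E^{-1}RQ_E^{-1}\|\le C\lambda^{-\eps}$. On the exceptional event we use the bound $C(1+\|H\|)/\eta$. A polynomially fine net of energies gives the supremum over $E$.

For the third bound, write
\[
(z'-\bar z)\cT=AR'-R^*A-R^*\big([H_0,A]+\lambda[V,A]\big)R' .
\]
We have $\|[H_0,A]\|\le C\eta$, and $\|Q_E^{\mp1}AQ_E^{\pm1}\|\le C$ by \eqref{slow}. By the first two bounds in \eqref{sand}, each term on the right has the form $QYQ$ with $\|Y\|\prec1$. Since $|z'-\bar z|\ge c\Delta$, the third bound follows.

\subsection{The local law}\label{sec92}

Suppose that $\lambda\|R\delta_x\|_4^2\prec b$ for some $b\in[\lambda,\lambda^{1/2}]$. By \eqref{sand} and Lemma \ref{lemF}(a), this holds with $b=\lambda^{1/2}$. The matrix $R$ is symmetric, so $|\nabla R_{xy}|\le\lambda\|R\delta_x\|_4\|R\delta_y\|_4$. Hence $|R_{xy}-\E R_{xy}|\prec b$.

Let $\epsilon=\diag(R_{xx}-\theta)$. Gaussian integration by parts in $R=M-M(\lambda V+\eta\theta)R$ gives
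\[
\E R=M+\eta M\,\E[\epsilon R].
\]
For a normalized plane wave $e_k$, put $y(k)^2=\E\|Re_k\|_2^2=\im m(k)/(K\eta)$. Then
\begin{equation}\label{mM}
|m-M|\le O_\prec(b\eta)\,|M|\,y .
\end{equation}
Since $y\le\eta^{-1}$ and $\int|M|\,dk\prec1$, we get $\E R_{xy}=G_{\tilde z}(x-y)+O_\prec(b)$. Thus $|\theta|$ is bounded by an absolute constant. By H\"older continuity,
\begin{equation}\label{weak}
|R_{xy}-G_{E+i0}(x-y)|\prec b .
\end{equation}
It also follows that $\im M\le CK\eta|M|^2$. So \eqref{mM} gives $y^2\le C|M|^2+|M|y$. Hence $y\le C|M|$, and $|m-M|\prec b\eta Q_E^4$.

\subsection{Proof of Lemma \ref{lemM}}

Let $f$ be a random vector, and let $|\nabla f|$ denote the function $x\mapsto|\nabla f(x)|$. For $2\le p\le r<\infty$,
\begin{equation}\label{vp}
\big\|\|f-\E f\|_p\big\|_{L^r}\le C\sqrt r\,\big\|\||\nabla f|\|_p\big\|_{L^r}.
\end{equation}
For $r=p$, this is Lemma \ref{lemG}(a) summed over $x$. For $r>p$, apply Lemma \ref{lemG}(a) also to $\|f-\E f\|_p$, whose gradient is at most $\||\nabla f|\|_p$.

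By \eqref{weak}, $\max_x|R_{xx}|\le C_0$ outside an event of negligible probability, where $C_0$ does not depend on $K$. The symmetric matrix $\eta|R_{xy}|^2$ then has row sums $\im R_{xx}/K\le C_0/K$. Its norm on $\ell^{p/2}$ is therefore at most $C_0/K$. Since $|\nabla u_E(x)|^2=\sum_y\eta|R_{xy}|^2|u_E(y)|^2$, we obtain
\[
\||\nabla u_E|\|_p\le(C_0/K)^{1/2}\,\|u_E\|_p .
\]
For $K\ge Cr$, the right side of \eqref{vp} can be absorbed. The exceptional event contributes negligibly. This proves the first bound of the lemma for $p<\infty$.

For $w_E$, with $\cT=R^*\Op(J)R'$,
\[
\partial_yw_E(x)=-\lambda\bar R_{xy}\,w_E(y)-\lambda\int\beta_t(E')\,\cT_{xy}\,u_{E'}(y)\,dE' .
\]
The first term is absorbed as before. By \eqref{sand}, the row and column sums of $\eta|\cT_{xy}|^2$ are $\prec\Delta^{-2}$. So the second term contributes at most $\int O_\prec(\Delta^{-1})\|u_{E'}\|_p\,dE'$ to $\||\nabla w_E|\|_p$. This proves the second bound.

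The case $p=\infty$ follows by taking $p$ large in $\|f\|_\infty\le\|f\|_p\le L^{3/p}\|f\|_\infty$. \qed

\subsection{End of the proof of Lemma \ref{lemR}}

Lemma \ref{lemM} and \eqref{maj} give
\[
\|R\delta_x\|_4\prec\|m\,\delta_x\|_4\le C\|Q_E^2\delta_0\|_4\prec1 .
\]
So Section \ref{sec92} applies with $b=\lambda$, which proves \eqref{local}. \qed

\section{Proof of Lemma \ref{lemP}}\label{sec10}

By \eqref{sand}, $\|R\delta_x\|_2\prec\lambda^{-1}$ and $\|R\|_{2\to4}\prec\kappa\lambda^{-1}$, and the same holds for $R'$. The Schwarz inequality and Schur's test give $\|P\|\prec1$. Shifts and conjugations do not affect the next two estimates, so we omit them there.

When $\partial_{x'}$ falls on the first factor of $P$, it gives $-\lambda\eta\,D_{x'}R'D_{x'}$, where $D_{x'}$ is multiplication by $R\delta_{x'}$. We have
\[
\|D_{x'}R'\|\le\|R\delta_{x'}\|_4\,\|R'\|_{2\to4}\prec\kappa\lambda^{-1},\qquad
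\Big\|\sum_{x'}D_{x'}^*D_{x'}\Big\|\prec\lambda^{-2}.
\]
Adjoints, and derivatives of the second factor in $\omega$ or $\omega'$, are treated in the same way. Thus both square functions in Lemma \ref{lemG}(b) have norm $\prec\lambda^6\kappa^2\lambda^{-4}$, and $\|P-\E P\|\prec\lambda\kappa$.

Next, $\varpi(q)=\eta L^{-3}\,\E\operatorname{tr}(e^{-iqx}Re^{iqx}R')$. Insert $R=Q_EY_EQ_E$ and the corresponding formula for $R'$. This gives
\[
|\varpi(q)|\prec\eta L^{-3}\|Q_Ee^{iqx}Q_{E'}\|_{HS}^2=\eta\,\Pi_{EE'}(q).
\]

Finally, let $P$ be pure, with $\rho=1$ and $|q|\le1$. After conjugation, we may assume that neither factor is conjugated. Up to a phase, $\varpi(q)=\eta\,\E\cS_{n0}$, where $\cS=RAR'$ and $A=e^{\pm iqx}\Theta_{n'}$ for suitable $n,n'$. Integration by parts, as in Section \ref{sec92}, gives
\[
\E\cS=M\big(A+\eta\,e^{\pm iqx}\,\E\cS_{00}\big)\E R'+\eta M\,\E[\epsilon\cS+\epsilon'R'],\qquad\epsilon'=\diag(\cS_{xx}-\E\cS_{xx}).
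\]
We have $|\cS_{00}|\prec\eta^{-1}$ and $\|\cS\delta_0\|_2\prec\eta^{-3/2}$. The rows and columns of $\cS$ have $\ell^4$ norm $\prec\kappa/\eta$. Hence $\|\epsilon'\|\prec\lambda\kappa/\eta$, by \eqref{local} and Lemma \ref{lemG}(a). By the Schwarz inequality, the $(n,0)$ entry of the last term is therefore $\prec\lambda\kappa/\eta$.

In the first term, replacing $\E R'$ by $M'$ changes the entry by $O_\prec(\lambda/\eta)$. What remains is $\prec\lambda^{-1}$, by the second bound in Lemma \ref{lemF}(b). Multiplying by $\eta$ gives $|\varpi(q)|\prec\lambda\kappa$. \qed

\end{document}
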